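\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{{\sf C}}
\newcommand{\sD}{{\sf D}}
\newcommand{\Rep}{{\sf Rep}}
\newcommand{\ot}{\otimes}
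\newcommand{\ov}{\overline}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Hyperlinear rigid $C^*$-tensor categories of bimodules over the hyperfinite $II_1$-factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define hyperlinearity for rigid $C^*$-tensor categories, and we prove that every countably generated hyperlinear category is a full category of bifinite bimodules over the hyperfinite $II_1$-factor. This extends the realization theorems of Popa and Hayashi--Yamagami beyond amenability. It applies, for instance, to the representation category of every second countable compact quantum group of Kac type whose von Neumann algebra is Connes embeddable. No exact commuting squares are needed: the bimodules are inductive limits along matrix contractions which respect the tensor product only approximately.
\end{abstract}

\section{Introduction}

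Ever since \cite{Jon83}, a central problem in subfactor theory has been to find out which symmetries occur in the hyperfinite $II_1$-factor $R$. For free group factors there is no restriction. Popa and Shlyakhtenko realized every standard invariant inside $L(\mathbb F_\infty)$ \cite{PS03}, and Brothier, Hartglass, and Penneys did the same for every countably generated rigid $C^*$-tensor category \cite{BHP12}. The latter paper starts from the following problem and its planar algebra version. We say $\sC$ is \underline{realized over $M$} if there is a fully faithful unitary tensor functor from $\sC$ to the bifinite $M-M$ bimodules.

\begin{quest}[{\cite[Questions 1.1 and 1.2]{BHP12}}]\label{quest:Main}
Which rigid $C^*$-tensor categories are realized over $R$?
\end{quest}

Amenable categories are, by theorems of Popa \cite{Pop94} and Hayashi and Yamagami \cite{HY00}. Non-amenable examples have come mainly from two sources. The first is actions of groups, including totally disconnected ones \cite{AV16}. The second is \emph{exact} biunitary matrices, i.e., commuting squares \cite{GHJ89,EK98}; see \cite{BC25,Nic26} for recent results. In particular, Banica and Vaes showed that a discrete Kac algebra acts outerly on $R$ if it has a faithful corepresentation in a matrix algebra or in $R$ (see \cite{Vae05} and the references there). Kitamura recently obtained the Temperley--Lieb--Jones invariant at every integer index at least $4$ in this way \cite{Kit26}.

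Exactness is a severe requirement: a group with property (T) which embeds in the unitary group of $R$ is residually finite \cite{Kir94}. We show that it can be dropped. Roughly, $\sC$ is \underline{hyperlinear} if it acts on some weighted graph satisfying the F\o lner condition, and the regular biunitary connection on that graph has its entries in a Connes embeddable algebra (Definition \ref{defn:Hyperlinear}). The graph need not be the fusion graph of $\sC$, and it may have a single vertex.

\begin{thm}\label{thm:Main}
Every countably generated hyperlinear rigid $C^*$-tensor category is realized over $R$. Hence every subfactor planar algebra whose even part is hyperlinear is the planar algebra of a subfactor of $R$.
\end{thm}

The next theorem shows the scope of the hypothesis.

\begin{thm}\label{thm:Examples}
A countably generated $\sC$ is hyperlinear, and so is realized over $R$, in each of the following cases.
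\begin{enumerate}[(1)]
\item $\sC$ is amenable.
\item $\sC=\Rep(G)$, where $G$ is a compact quantum group of Kac type and $L^\infty(G)$, with its Haar trace, is Connes embeddable.
\item $\sC$ has a dimension preserving unitary tensor functor to an amenable category, and the face algebra of this functor (Appendix \ref{sec:Face}) is Connes embeddable.
\end{enumerate}
\end{thm}

A functor as in (3) exists for the even part of every planar subalgebra of an amenable subfactor planar algebra. So any such subalgebra which does not occur in $R$ yields a specific counterexample to the Connes embedding problem.

\begin{rem}
The hypothesis in (2) is hyperlinearity of the dual of $G$ in the sense of \cite{BCV17}. Among discrete quantum groups, it is inherited by subgroups, by free products amalgamated over amenable subgroups \cite{BDJ08}, and by graph products \cite{Cas16}. It also holds for quantum groups with no faithful corepresentation in $R$. An example is the free product of any hyperlinear one with Thom's hyperlinear Kazhdan group \cite{Tho10}, which is not residually finite. On the other hand, \cite{Vae05,Kit26} produce genuine actions of the dual of $G$, while we realize only the category.
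\end{rem}

The proof of Theorem \ref{thm:Main} has three parts.
\begin{enumerate}[(1)]
\item We cut the connection down to F\o lner sets and replace its entries by matrices. The resulting \underline{models} are contractions, exactly natural in the object, and approximately multiplicative (Section \ref{sec:Models}).
\item We stack a sequence of models with summable errors. Their Bratteli diagram gives a UHF algebra, and each $X\in\sC$ gives an inductive system of finite dimensional bimodules. The errors vanish in the limit, so the limit bimodules $\cH_X$ form an exact tensor functor (Sections \ref{sec:Factor}--\ref{sec:Fusion}).
\item We use regularity of the connection to show that $\cH_X$ has no central vectors for simple $X\neq1$. This makes the functor full (Section \ref{sec:Central}).
\end{enumerate}
Stacking approximate representations with summable errors goes back to Ocneanu's model action of an amenable group \cite{Ocn85}. Limits along approximately multiplicative contractions appear in the work of Blackadar and Kirchberg \cite{BK97}. For exact connections on finite graphs, our bimodules are the familiar string bimodules \cite{EK98}.

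The Bernoulli shift can be built into the same proof, which gives a statement covering all countable groups as well.

\begin{thm}\label{thm:Graded}
Let $\sC=\bigoplus_{g\in\Gamma}\sC_g$ be countably generated and graded by a countable group. Suppose some amenable weighted module of $\sC$ has an embeddable connection which is regular at every simple $X\neq1$ in $\sC_e$. Then $\sC$ is realized over $R$.
\end{thm}

These results do not answer Question \ref{quest:Main} completely, and we prove no obstruction to realization over $R$. Two kinds of categories remain. Some have an amenable module whose connection is not embeddable; non-embeddable algebras exist by \cite{JNVWY20}. Others have no amenable module at all, including the Temperley--Lieb--Jones categories in Popa's conjectured index gap \cite{Pop23} (see Appendix \ref{sec:Limits}).

\section{Tensor categories and connections}

\begin{nota}
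Throughout, $\sC$ is a strict, countably generated rigid $C^*$-tensor category with simple unit, closed under direct sums and subobjects. We fix a set $\Irr(\sC)\ni 1$ of representatives of the simple objects, which is countable, and we write $d(X)$ for the dimension of $X$. See \cite{NT13} for standard solutions of the conjugate equations. The symbol $\tr$ denotes the non-normalized trace of a matrix.

An $I\times J$-graded space is a family $H=(H_{ij})$ of Hilbert spaces. Maps between graded spaces always preserve the grading, and
$$
(H\ot K)_{ij}=\bigoplus_k H_{ik}\ot K_{kj}.
$$
A $J$-graded space is the case where $I$ is a point. We suppress the associators.
\end{nota}

\subsection{Weighted modules}

\begin{defn}
A \underline{module} of $\sC$ is a unitary tensor functor $F$ from $\sC$ to $I\times I$-graded spaces, where $I$ is countable and every row and column of each $F(X)$ has finite total dimension. We write
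$$
m\colon F(X)\ot F(Y)\to F(X\ot Y)
$$
for its structure unitaries, we take $F(1)_{ij}=\delta_{ij}\C$, and we set $n^X_{ij}=\dim F(X)_{ij}$. Rigidity gives $n^{\ov X}_{ij}=n^X_{ji}$. A \underline{weight} is a function $\mu\colon I\to(0,\infty)$ such that for all $X$,
\begin{equation}\label{eqn:Weight}
\sum_j n^X_{ij}\mu_j=d(X)\mu_i,\qquad\text{and hence}\qquad\sum_i \mu_i n^X_{ij}=d(X)\mu_j .
\end{equation}
For a finite non-empty $J\subset I$, put
$$
|J|_\mu=\sum_{i\in J}\mu_i^2
\qquad\text{and}\qquad
\partial_XJ=\frac1{|J|_\mu}\sum_{i\in J,\ j\notin J}\mu_i\, n^X_{ij}\,\mu_j .
$$
The weighted module $(F,\mu)$ is \underline{amenable} if $\inf_J\partial_XJ=0$ for all $X\in\sC$.
\end{defn}

One should think of $I$ as the vertex set of a graph with $n^X_{ij}$ edges of color $X$ from $i$ to $j$. Since $\partial_{X\oplus Y}J=\partial_XJ+\partial_YJ$, one set $J$ can be chosen to work for finitely many objects at once.

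\subsection{Connections and hyperlinearity}

\begin{defn}\label{defn:Connection}
Let $(F,\mu)$ be a weighted module. Let $\cN\subset B(K)$ be a von Neumann algebra with a normal faithful semifinite trace $\Tr$ and pairwise orthogonal projections $(p_{ij})_{i,j\in I}$ such that $\Tr(p_{ij})=\mu_i\mu_j$. Set $V_{ij}=p_{ij}K$. A \underline{connection} is a family of unitaries
$$
U_X\colon F(X)\ot V\to V\ot F(X),
$$
natural in $X$, with $U_1=\id$ and
\begin{equation}\label{eqn:Mult}
U_{X\ot Y}(m\ot1)=(1\ot m)(U_X\ot1)(1\ot U_Y),
\end{equation}
whose coefficients lie in $\cN$. Here the \underline{coefficient} at $a\in F(X)_{ik}$ and $b\in F(X)_{lj}$ is
$$
u_X(b,a)=(1\ot b^*)U_X(a\ot1)\colon V_{kj}\to V_{il},
\qquad
\vcenter{\xymatrix@R=16pt{i\ar[r]^a\ar@{.}[d]&k\ar@{.}[d]\\ l\ar[r]_b&j}}
$$
and we require $u_X(b,a)\in p_{il}\cN p_{kj}$. The connection is called
\begin{itemize}
\item \underline{regular at $X$} if $\Tr(u_X(b,a))=0$ for all $i,j$ and all loops $a\in F(X)_{ii}$ and $b\in F(X)_{jj}$,
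\item \underline{regular} if it is regular at every simple $X\neq1$, and
\item \underline{embeddable} if for every finite sum $p$ of the $p_{ij}$, the corner $p\cN p$ embeds in $R^\omega$ preserving the normalized trace.
\end{itemize}
\end{defn}

\begin{defn}\label{defn:Hyperlinear}
The category $\sC$ is \underline{hyperlinear} if it has an amenable weighted module with a regular embeddable connection.
\end{defn}

By restricting and tensoring connections, one sees that hyperlinearity passes to full tensor subcategories and to Deligne products.

\subsection{Examples}

\begin{ex}\label{ex:Kac}
Let $G$ be a compact quantum group of Kac type and $\sC=\Rep(G)$. Take $I$ to be a point and $F$ the forgetful functor. The Kac condition says $\dim F(X)=d(X)$, so $\mu=1$ is a weight, and $\partial_XI=0$. Let $\cN=L^\infty(G)$ with its Haar trace. Let $U_X$ be the unitary $u^X\in B(F(X))\ot\cN$ defining the representation $X$, followed by the flip. Naturality is the definition of an intertwiner, and \eqref{eqn:Mult} is the formula $u^{X\ot Y}=u^X_{13}u^Y_{23}$. The connection is regular because the Haar state kills the coefficients of non-trivial irreducible representations. This proves Theorem \ref{thm:Examples}(2).
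\end{ex}

\begin{ex}\label{ex:Regular}
The \underline{regular module} has $I=\Irr(\sC)$, $\mu_i=d(i)$, and
$$
F(X)_{ij}=\sC(i\to X\ot j),\qquad \langle a,b\rangle1_i=b^*a,\qquad m(a\ot a')=(1_X\ot a')a .
$$
If $\sC$ is amenable, it satisfies the following F\o lner condition \cite{HI98,Kye08}: for all $X$ and $\e>0$, there is a finite $J$ such that the set $J_0$ of $i\in J$ having $n^X_{ij}\neq0$ for some $j\notin J$ satisfies $|J_0|_\mu<\e|J|_\mu$. By \eqref{eqn:Weight}, $\partial_XJ\le d(X)\e$, so the regular module is amenable.
\end{ex}

Theorem \ref{thm:Examples}(1) now follows from the next lemma.

\begin{lem}
The regular module has a regular embeddable connection.
\end{lem}
\begin{proof}
For $Z\in\Irr(\sC)$, let $V^Z_{ij}=\sC(i\to j\ot Z)$. The maps
$$
a\ot w\mapsto(1_X\ot w)a\qquad\text{and}\qquad w\ot b\mapsto(b\ot1_Z)w
$$
identify both $(F(X)\ot V^Z)_{ij}$ and $(V^Z\ot F(X))_{ij}$ unitarily with $\sC(i\to X\ot j\ot Z)$. This defines natural unitaries $U^Z_X$. They satisfy \eqref{eqn:Mult}, since both sides become the identity of $\sC(i\to X\ot Y\ot j\ot Z)$. Take the direct sum over $Z$, with
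$$
\cN=\prod_Z B\Big(\bigoplus_{i,j}V^Z_{ij}\Big)\qquad\text{and}\qquad\Tr((x_Z)_Z)=\sum_Zd(Z)\tr(x_Z).
$$
Then $\Tr(p_{ij})=d(\ov j\ot i)=\mu_i\mu_j$, and the corners $p\cN p$ are finite dimensional.

Let $X\neq1$ be simple, let $a\in F(X)_{ii}$, and let $b\in F(X)_{jj}$. As $w$ runs over an orthonormal basis of $V^Z_{ij}$,
$$
\Tr(u_X(b,a))\,1_i=\sum_{Z,w}d(Z)\,w^*(b^*\ot1_Z)(1_X\ot w)\,a .
$$
Let $c\colon1\to j\ot\ov j$ be a standard coevaluation, and write $w=(1_j\ot\tilde w)(c\ot1_i)$ with $\tilde w\colon\ov j\ot i\to Z$. Frobenius reciprocity preserves the trace inner product, so $\sum_{Z,w}d(Z)\tilde w^*\tilde w=d(i)1_{\ov j\ot i}$. Hence the sum above equals $d(i)(f\ot1_i)a$, where
$$
f=c^*(b^*\ot1_{\ov j})(1_X\ot c)\in\sC(X\to1)=(0).\qedhere
$$
\end{proof}

\section{Matrix models for connections}

\begin{assumption}
In this section and the next, $(F,\mu)$ is an amenable weighted module of $\sC$ with an embeddable connection $U$. We do not yet assume regularity.
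\end{assumption}

\subsection{Models}\label{sec:Models}

For a finite non-empty $J\subset I$, let $F_J(X)$ be the restriction of $F(X)$ to $J\times J$. The unitary $m$ restricts to an isometry $F_J(X)\ot F_J(Y)\to F_J(X\ot Y)$, which we still call $m$. These isometries are natural and associative. We call $v\colon J\to(0,\infty)$ \underline{balanced} if $v_i/\mu_i\le2v_j/\mu_j$ for all $i,j\in J$.

\begin{defn}
A \underline{model} on $(J,J')$ is a finite dimensional $J\times J'$-graded space $W$ together with contractions
$$
S_X\colon F_J(X)\ot W\to W\ot F_{J'}(X),
$$
natural in $X$, with $S_1=\id$. We denote their coefficients by $s_X(b,a)$. The \underline{defect} is
$$
\Delta_{X,Y}=S_{X\ot Y}(m\ot1)-(1\ot m)(S_X\ot1)(1\ot S_Y).
$$
If $W\ne0$ and $T$ is a map of finite dimensional $J\times J'$-graded spaces, we set
\begin{equation}\label{eqn:WNorm}
\|T\|_W^2=\frac{\sum_{i,j}\mu_i\mu_j\tr(T_{ij}^*T_{ij})}{\sum_{i,j}\mu_i\mu_j\dim W_{ij}} .
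\end{equation}
\end{defn}

By semisimplicity, any choice of contractions $S_Z$ for $Z\in\Irr(\sC)\setminus\{1\}$ extends uniquely to a model. Explicitly, $S_X=\sum_r(1\ot F(v_r))S_{Z_r}(F(v_r)^*\ot1)$, where the isometries $v_r\colon Z_r\to X$ decompose $X$ into simple objects.

\begin{lem}\label{lem:Model}
Let $J,J'\subset I$ and $\cS\subset\Irr(\sC)$ be finite and non-empty, and let $\e>0$. There is a model on $(J,J')$ such that:
\begin{enumerate}[(1)]
\item $\dim W_{ij}=\alpha_i\beta_j$, where $\alpha$ and $\beta$ are balanced vectors of integers at least $2$;
\item $\|\Delta_{X,Y}\|_W\le\e+(d(Y)\,\partial_XJ')^{1/2}$ for all $X,Y\in\cS$;
\item if $X\in\cS$ and $U$ is regular at $X$, then $|\tr(s_X(b,a))|\le\e\dim W_{ij}$ for all $(i,j)\in J\times J'$ and all unit vectors $a\in F(X)_{ii}$ and $b\in F(X)_{jj}$.
\end{enumerate}
\end{lem}
\begin{proof}
\underline{Step 1: truncation.}
Let $V^0$ be the restriction of $V$ to $J\times J'$, and let $p=\sum_{(i,j)\in J\times J'}p_{ij}$. Let
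$$
U^0_X\colon F_J(X)\ot V^0\to V^0\ot F_{J'}(X)
$$
be the compression of $U_X$. These maps are natural contractions, given by finite matrices over $p\cN p$. Define their defect $\Delta^0$ as for a model. We measure it by \eqref{eqn:WNorm}, with $\tr\ot\Tr$ in place of $\tr$ and $\Tr(p_{ij})$ in place of $\dim W_{ij}$. The denominator is then $|J|_\mu|J'|_\mu$.

Fix $(i,j)\in J\times J'$. The map $(U_X\ot1)(1\ot U_Y)$ restricts to an isometry
$$
A\colon\big(F_J(X)\ot F_J(Y)\ot V^0\big)_{ij}\longrightarrow\bigoplus_{l,l'\in I}V_{il}\ot F(X)_{ll'}\ot F(Y)_{l'j}.
$$
By \eqref{eqn:Mult}, the first term of $\Delta^0_{X,Y}$ keeps the summands with $l\in J'$. The second term keeps those with $l,l'\in J'$. So $(\Delta^0_{X,Y})_{ij}=(1\ot m)QA$, where $Q$ projects onto the summands with $l\in J'$ and $l'\notin J'$. The trace of $A^*QA$ is at most that of $Q$. Using \eqref{eqn:Weight}, we get
$$
\|\Delta^0_{X,Y}\|^2\le\frac1{|J|_\mu|J'|_\mu}\sum_{i\in J,\ j\in J'}\mu_i\mu_j\sum_{l\in J',\ l'\notin J'}\mu_i\mu_l\,n^X_{ll'}n^Y_{l'j}\le d(Y)\,\partial_XJ' .
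$$

\underline{Step 2: lifting.}
The coefficients of the $U^0_X$ generate a separable subalgebra of $p\cN p$. Embed it in a tracial ultraproduct $\prod_\omega M_{N_k}(\C)$. Lift the $p_{ij}$ to partitions of unity in $M_{N_k}(\C)$, with ranges $W^{(k)}_{ij}$. For each simple $Z\neq1$, lift the matrices $(U^0_Z)_{ij}$ to contractions, and compress these by the lifted source and range projections. This gives a model on $W^{(k)}$ for every $k$. By naturality, its maps $S_X$ lift $U_X^0$ for all $X$. Thus as $k\to\omega$,
\begin{equation}\label{eqn:Limits}
\frac{\dim W^{(k)}_{ij}}{N_k}\to\frac{\mu_i\mu_j}{\Tr(p)},\qquad
\|\Delta_{X,Y}\|_{W^{(k)}}\to\|\Delta^0_{X,Y}\|,\qquad
\frac{\tr(s_X(b,a))}{\dim W^{(k)}_{ij}}\to\frac{\Tr(u_X(b,a))}{\mu_i\mu_j}.
\end{equation}
The last limit is uniform over unit loops $a$ at $i$ and $b$ at $j$, since the loop spaces are finite dimensional.

\underline{Step 3: padding.}
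Let $c_k=\max_{i,j}\dim W^{(k)}_{ij}/(\mu_i\mu_j)$, which is bounded away from $0$. Put $\alpha_i=\lceil k\mu_i\rceil$ and $\beta_j=\lceil kc_k\mu_j\rceil$. Then $\alpha_i\beta_j\ge k^2\dim W^{(k)}_{ij}$, and the ratio of the two sides tends to $1$ along $\omega$. Take $k^2$ copies of the model on $W^{(k)}$. Add a summand, on which $S_Z=0$ for all simple $Z\neq1$, to bring the dimensions up to $\alpha_i\beta_j$. The added summand has relative dimension tending to $0$, and all the maps involved are uniformly bounded. So the last two limits in \eqref{eqn:Limits} are unchanged. Hence (1)--(3) hold for $\omega$-almost all $k$.
\end{proof}

\subsection{The factor $M$}\label{sec:Factor}

Choose finite sets $1\in\cS_0\subset\cS_1\subset\cdots$ with union $\Irr(\sC)$. By amenability, there are finite sets $J_n\subset I$ with
$$
d(Y)\,\partial_XJ_n\le4^{-n}\qquad\text{for all }X,Y\in\cS_n .
$$
Write $F_n=F_{J_n}$. For $n\ge1$, apply Lemma \ref{lem:Model} to $(J_{n-1},J_n)$, $\cS_n$, and $\e=2^{-n}$. We get a model $(W^n,S^n)$ with defect $\Delta^n$ and dimensions $\alpha^n_i\beta^n_j$. Decomposing into simple objects and using naturality, we see that for all $X,Y\in\sC$,
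\begin{equation}\label{eqn:Summable}
\partial_XJ_n\to0\qquad\text{and}\qquad r_n(X,Y):=2\sum_{k>n}\|\Delta^k_{X,Y}\|_{W^k}\to0 .
\end{equation}

Let $H^0$ be the $J_0$-graded space with every component equal to $\C$, and set
$$
H^n=H^{n-1}\ot W^n,\qquad B_n=\End(H^n)=\bigoplus_{j\in J_n}B(H^n_j).
$$
We include $B_{n-1}$ in $B_n$ by $x\mapsto x\ot1_{W^n}$, and we put $B=\bigcup_nB_n$.

\begin{lem}\label{lem:Factor}
The algebra $B$ has a unique tracial state $\tau$, and its weak closure $M$ in the GNS representation is isomorphic to $R$. For $n\geq1$, let $h^n_j=\dim H^n_j$, and let $t^n_j$ be the trace of a minimal projection in $B(H^n_j)$. Then $h^n$ and $t^n$ are balanced.
\end{lem}
\begin{proof}
Identify $W^n_{ij}$ with $\C^{\alpha^n_i}\ot\C^{\beta^n_j}$, and let $K_n=\bigoplus_iH^{n-1}_i\ot\C^{\alpha^n_i}$. Then $H^n_j=K_n\ot\C^{\beta^n_j}$, and $B_{n-1}\subset B(K_n)\subset B_n$. So $B$ is an increasing union of full matrix algebras of unbounded size. Moreover, $h^n_j=\beta^n_j\dim K_n$ and $t^n_j=\alpha^{n+1}_j/\dim K_{n+1}$.
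\end{proof}

For a map $T$ of finite dimensional $J_n$-graded spaces, set $\|T\|_2^2=\sum_jt^n_j\tr(T_j^*T_j)$. As usual, $\|TT'\|_2$ is at most $\|T\|\|T'\|_2$ and at most $\|T\|_2\|T'\|$. Since $t^n_i=\sum_j\dim(W^{n+1}_{ij})t^{n+1}_j$, we have $\|T\ot1_{W^{n+1}}\|_2=\|T\|_2$.

Let $n\ge2$. The ratio $h^{n-1}_it^n_j/(\mu_i\mu_j)$ varies by a factor of at most $4$ over $J_{n-1}\times J_n$, and $\sum_{i,j}h^{n-1}_it^n_j\dim W^n_{ij}=1$. Hence for a map $T$ of $J_{n-1}\times J_n$-graded spaces,
\begin{equation}\label{eqn:Compare}
\|1_{H^{n-1}}\ot T\|_2\le2\|T\|_{W^n}.
\end{equation}
The constant does not depend on the size of $H^{n-1}$. This is what allows the errors to be summed.

\subsection{Some finite dimensional bimodules}

\begin{defn}
For $n\ge1$ and $X\in\sC$, let $E_n(X)=\Hom(H^n,H^n\ot F_n(X))$. For $\xi\in E_n(X)$ and $\eta\in E_n(Y)$, define
$$
\xi\cdot\eta=(1\ot m)(\xi\ot1_{F_n(Y)})\,\eta\in E_n(X\ot Y).
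$$
This product is associative, and $E_n(1)=B_n$. So $E_n(X)$ is a $B_n-B_n$ bimodule. A morphism $f\colon X\to Y$ acts by $\xi\mapsto(1\ot F(f))\xi$. For $n\geq2$, define
$$
\iota\colon E_{n-1}(X)\to E_n(X),\qquad\iota(\xi)=(1\ot S^n_X)(\xi\ot1_{W^n}).
$$
If $\xi\in E_n(X)$ and $k\ge n$, we write $\xi^k$ for the image of $\xi$ in $E_k(X)$.
\end{defn}

The map $\iota$ is $B_{n-1}$-bilinear and natural in $X$, and for $X=1$ it is the inclusion. Since $S^n_X$ is a contraction,
\begin{equation}\label{eqn:Decreasing}
\iota(\xi)^*\iota(\xi)\le\xi^*\xi\quad\text{in }B .
\end{equation}
In particular, $\iota$ is contractive for both $\|\cdot\|$ and $\|\cdot\|_2$.

\begin{lem}\label{lem:Estimates}
Let $\xi\in E_n(X)$ and $\eta\in E_n(Y)$. Then:
\begin{enumerate}[(1)]
\item $\|\xi\cdot\eta\|\le\|\xi\|\|\eta\|$ and $\|\xi\cdot\eta\|_2\le\|\xi\|\|\eta\|_2$;
\item $\|\xi\cdot\eta\|_2\le(2d(Y))^{1/2}\|\xi\|_2\|\eta\|$;
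\item $\|(\xi\cdot\eta)^k-\xi^k\cdot\eta^k\|_2\le r_n(X,Y)\|\xi\|\|\eta\|$ for all $k\ge n$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is clear. Since $t^n$ is balanced, \eqref{eqn:Weight} gives $\sum_{j\in J_n}n^Y_{ij}t^n_j\le2d(Y)t^n_i$. So
$$
\|\xi\ot1_{F_n(Y)}\|_2^2=\sum_{i,j\in J_n}n^Y_{ij}t^n_j\tr(\xi_i^*\xi_i)\le2d(Y)\|\xi\|_2^2,
$$
which proves (2). For (3), slide $\xi$ past $S_Y^{n+1}$ to obtain
$$
\iota(\xi)\cdot\iota(\eta)=\big(1_{H^n}\ot(1\ot m)(S^{n+1}_X\ot1)(1\ot S^{n+1}_Y)\big)(\xi\ot1\ot1)(\eta\ot1).
$$
Therefore
$$
\iota(\xi\cdot\eta)-\iota(\xi)\cdot\iota(\eta)=(1_{H^n}\ot\Delta^{n+1}_{X,Y})(\xi\ot1\ot1)(\eta\ot1).
$$
By \eqref{eqn:Compare}, this has $2$-norm at most $2\|\Delta^{n+1}_{X,Y}\|_{W^{n+1}}\|\xi\|\|\eta\|$. Now sum over the levels $n+1,\dots,k$, using that $\iota$ is contractive for both norms.
\end{proof}

\section{The category of bimodules over $M$}

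\subsection{The bimodules $\cH_X$}

Let $E(X)$ be the algebraic inductive limit of the $E_n(X)$. For $\xi\in E(X)$, the sequence $(\xi^k)^*\xi^k$ is decreasing by \eqref{eqn:Decreasing}, so it converges in $M$ in $2$-norm. By polarization, the $2$-norm limit
$$
\langle\xi|\eta\rangle_M=\lim_k\,(\xi^k)^*\eta^k\in M
$$
exists for all $\xi,\eta\in E(X)$.

\begin{defn}
Let $\cH_X$ be the Hilbert space obtained by separation and completion of $E(X)$ for the form $\langle\eta,\xi\rangle=\tau(\langle\xi|\eta\rangle_M)$. We write $[\xi]$ for the class of $\xi$. Note that $\|[\xi]\|\le\|\xi^k\|_2$ whenever $\xi^k$ is defined.
\end{defn}

\begin{lem}\label{lem:Bimodule}
Each $\cH_X$ is a normal $M-M$ bimodule, and $\cH_1=L^2(M)$. The vectors $[\xi]$ are left and right bounded, and their right $M$-valued inner product is $\langle\xi|\eta\rangle_M$. The assignment $X\mapsto\cH_X$ is a $*$-functor.
\end{lem}
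\begin{proof}
The left and right actions of $B_n$ on $(E_k(X),\|\cdot\|_2)$ are commuting $*$-representations for all $k\ge n$. Hence they pass to $\cH_X$. For $x\in B$ and $\xi\in E_n(X)$, Lemma \ref{lem:Estimates} gives
$$
\|[\xi]x\|\le\|\xi\|\|x\|_2\qquad\text{and}\qquad\|x[\xi]\|\le(2d(X))^{1/2}\|\xi\|\|x\|_2 .
$$
So for a dense set of vectors, both vector functionals on $B$ are dominated by multiples of $\tau$. It follows that the two actions extend normally to $M$, and that these vectors are bounded. The identity $\langle[\eta]x,[\xi]\rangle=\tau(\langle\xi|\eta\rangle_Mx)$ for $x\in B$ identifies the inner product. Finally, morphisms act $*$-functorially by bimodule maps at each level, and they commute with $\iota$.
\end{proof}

\subsection{Connes' fusion}\label{sec:Fusion}

Let $\xi\in E(X)$ and $\eta\in E(Y)$. By Lemma \ref{lem:Estimates}(3) and \eqref{eqn:Summable}, the sequence $[\xi^k\cdot\eta^k]$ is Cauchy in $\cH_{X\ot Y}$. Its limit $\xi\star\eta$ satisfies
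\begin{equation}\label{eqn:Star}
\big\|\xi\star\eta-[\xi^k\cdot\eta^k]\big\|\le r_k(X,Y)\|\xi^k\|\|\eta^k\| .
\end{equation}

\begin{lem}\label{lem:Fusion}
The formula $[\xi]\ot[\eta]\mapsto\xi\star\eta$ defines an $M-M$ bilinear unitary
$$
\phi_{X,Y}\colon\cH_X\ot_M\cH_Y\to\cH_{X\ot Y}.
$$
\end{lem}
\begin{proof}
We first show the map is isometric. Let $\xi,\tilde\xi\in E(X)$ and $\eta,\tilde\eta\in E(Y)$. Put $x_k=(\xi^k)^*\tilde\xi^k$, so that $x_k\to x=\langle\xi|\tilde\xi\rangle_M$ in $2$-norm. By Lemma \ref{lem:Estimates}(3), and because $m$ is an isometry,
$$
\langle\tilde\xi\star\tilde\eta,\xi\star\eta\rangle
=\lim_k\tau\big((\xi^k\cdot\eta^k)^*(\tilde\xi^k\cdot\tilde\eta^k)\big)
=\lim_k\tau\big((\eta^k)^*(x_k\cdot\tilde\eta^k)\big).
$$
Replace $x_k$ by $x_n$ for a fixed $n$. By Lemma \ref{lem:Estimates}(2), this changes the limit by at most a constant times $\|x-x_n\|_2$, and the new limit is $\langle x_n[\tilde\eta],[\eta]\rangle$. Letting $n\to\infty$, we find
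$$
\langle\tilde\xi\star\tilde\eta,\xi\star\eta\rangle=\big\langle\langle\xi|\tilde\xi\rangle_M[\tilde\eta],[\eta]\big\rangle ,
$$
which is the inner product in the Connes' fusion. The tensors $[\xi]\ot[\eta]$ span a dense subspace by Lemma \ref{lem:Bimodule}. So $\phi_{X,Y}$ is a well-defined isometry. It is $B$-bilinear, hence $M$-bilinear.

For surjectivity, take $\zeta\in E_n(X\ot Y)$ with $\|\zeta\|\le1$, and let $k\ge n$. As $h^k$ is balanced,
$$
\dim(H^k\ot F_k(X))_j=\sum_{i\in J_k}h^k_in^X_{ij}\le2d(X)h^k_j .
$$
Hence there are contractions $\xi_1,\dots,\xi_N\in E_k(X)$ with $\sum_s\xi_s\xi_s^*=1$, where $N=\lceil2d(X)\rceil$ does not depend on $k$. The contractions $\eta_s=(\xi_s^*\ot1)(1\ot m^*)\zeta^k\in E_k(Y)$ satisfy
$$
\sum_{s=1}^N\xi_s\cdot\eta_s=(1\ot mm^*)\zeta^k .
$$
The projection $1-mm^*$ on $F_k(X\ot Y)$ corresponds to the paths whose middle vertex lies outside $J_k$. Since $h^k$ and $t^k$ are balanced and $\sum_ih^k_it^k_i=1$, we have $h^k_it^k_j\le4\mu_i\mu_j/|J_k|_\mu$. Thus
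$$
\|1\ot(1-mm^*)\|_2^2=\sum_{i,j\in J_k}h^k_it^k_j\sum_{l\notin J_k}n^X_{il}n^Y_{lj}\le4d(Y)\,\partial_XJ_k .
$$
Together with \eqref{eqn:Star}, this gives
$$
\Big\|[\zeta]-\sum_{s=1}^N\xi_s\star\eta_s\Big\|\le2\big(d(Y)\,\partial_XJ_k\big)^{1/2}+N\,r_k(X,Y).
$$
The right hand side tends to $0$ by \eqref{eqn:Summable}, so $[\zeta]$ lies in the range of $\phi_{X,Y}$.
\end{proof}

\begin{lem}\label{lem:Functor}
The maps $\phi_{X,Y}$ make $X\mapsto\cH_X$ a unitary tensor functor.
\end{lem}
\begin{proof}
Naturality is inherited from $m$, and $\phi_{1,X}$ and $\phi_{X,1}$ are the module actions. For associativity, let $\xi\in E(X)$, $\eta\in E(Y)$, and $\zeta\in E(Z)$. Since $[\zeta]$ is left bounded, \eqref{eqn:Star} gives
$$
\phi_{X\ot Y,Z}\big((\xi\star\eta)\ot[\zeta]\big)=\lim_k\,(\xi^k\cdot\eta^k)\star\zeta=\lim_k\,[(\xi^k\cdot\eta^k)\cdot\zeta^k].
$$
Since $[\xi]$ is right bounded, we get in the same way
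$$
\phi_{X,Y\ot Z}\big([\xi]\ot(\eta\star\zeta)\big)=\lim_k\,[\xi^k\cdot(\eta^k\cdot\zeta^k)].
$$
The two sequences are equal, because the product at level $k$ is associative.
\end{proof}

\subsection{Central vectors}\label{sec:Central}

\begin{lem}\label{lem:Central}
If $X\in\Irr(\sC)$ and $U$ is regular at $X$, then $\cH_X$ has no non-zero $M$-central vector.
\end{lem}
\begin{proof}
Let $P_k$ be the average of $\xi\mapsto u\cdot\xi\cdot u^*$ over the unitary group of $B_k$. It is the orthogonal projection of $E_k(X)$ onto its $B_k$-central elements. These have an orthogonal basis consisting of the maps
$$
e_{j,b}\colon H^k_j\to H^k_j\ot F(X)_{jj},\qquad v\mapsto v\ot b,
$$
where $j\in J_k$ and $b$ runs over an orthonormal basis of $F(X)_{jj}$. Note that $\|e_{j,b}\|_2^2=h^k_jt^k_j$, and that $n^X_{jj}\le d(X)$ by \eqref{eqn:Weight}.

Let $\xi\in E_{k-1}(X)$, where $k\geq 2$ and $X\in\cS_k$. We compute a trace on $H^k_j=\bigoplus_iH^{k-1}_i\ot W^k_{ij}$. Only the diagonal blocks contribute, so
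$$
\tau\big(e_{j,b}^*\,\iota(\xi)\big)=t^k_j\sum_{i\in J_{k-1}}\sum_a\tr\big((1\ot a^*)\xi_i\big)\,\tr\big(s^k_X(b,a)\big),
$$
where $a$ runs over an orthonormal basis of $F(X)_{ii}$. By Lemma \ref{lem:Model}(3), the modulus is at most
$$
t^k_j\sum_id(X)\,h^{k-1}_i\|\xi\|\,2^{-k}\dim W^k_{ij}=2^{-k}d(X)\|\xi\|\,h^k_jt^k_j .
$$
Summing over the basis $(e_{j,b})$, we conclude that
\begin{equation}\label{eqn:Central}
\|P_k\iota(\xi)\|_2\le2^{-k}d(X)^{3/2}\|\xi\| .
\end{equation}

Now let $\zeta\in\cH_X$ be central, and let $\xi\in E_n(X)$. For $k>n$, we have $\langle[\xi],\zeta\rangle=\langle[P_k\xi^k],\zeta\rangle$. By \eqref{eqn:Central} applied to $\xi^{k-1}$, this tends to $0$ as $k\to\infty$. So $\zeta$ is orthogonal to a dense subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Graded}]
Let $\Gamma$ act outerly on $R$, for instance by the shift on $\bigotimes_{\Gamma\times\mathbb N}M_2(\C)$. Let $L_g$ be $L^2(R)$ with its right action twisted by $g$. Then $L_g\ot_RL_h\cong L_{gh}$ associatively, and $L_g$ has no non-zero central vector for $g\neq e$. For $X\in\sC_g$, set
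$$
\Phi(X)=\cH_X\ot L_g,
$$
and extend additively. By Lemma \ref{lem:Functor}, $\Phi$ is a unitary tensor functor to bimodules over $P=M\,\ov\ot\,R\cong R$.

Let $X\neq1$ be simple. If $X\notin\sC_e$, then $\Phi(X)$ has no non-zero $1\ot R$-central vector. If $X\in\sC_e$, it has no non-zero $M\ot1$-central vector, by Lemma \ref{lem:Central}. As $P$ is a factor, it follows that
$$
\Phi\colon\sC(1\to Z)\to\Hom_{P-P}(L^2(P),\Phi(Z))
$$
is bijective for every simple $Z$, and hence for every $Z$. A tensor functor preserves the conjugate equations, so it commutes with Frobenius reciprocity. Taking $Z=Y\ot\ov X$ shows that $\Phi$ is bijective on $\sC(X\to Y)$.

It remains to see that $\Phi(X)$ is bifinite for simple $X$. We know it is irreducible, and $\Phi(X)\ot_P\Phi(\ov X)$ has a non-zero central vector. Such a vector is a non-zero bimodule map $T\colon\ov{\Phi(\ov X)}\to\Phi(X)$ which is Hilbert--Schmidt for the canonical trace on right $P$-linear maps. By irreducibility, $TT^*$ is a non-zero scalar. So $\Phi(X)$ has finite right dimension. Using $\Phi(\ov X)\ot_P\Phi(X)$ gives finite left dimension.
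\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
The first statement is Theorem \ref{thm:Graded} for the trivial grading. A subfactor planar algebra is determined by its even part $\sC$ together with a $Q$-system in $\sC$. A realization of $\sC$ over a $II_1$-factor turns this $Q$-system into a finite index extension with the given standard invariant (see, e.g., \cite{CHJP22}). A finite index extension of $R$ is hyperfinite.
\end{proof}

\appendix
\section{Appendix}

\subsection{The face algebra of a tracial module}\label{sec:Face}

We show that on a tracial module a regular connection always exists, so that only its embeddability is in question. The algebra below is Hayashi's face algebra \cite{Hay96}, extended to infinite $I$ by De Commer and Timmermann \cite{DCT15}.

Call $(F,\mu)$ \underline{tracial} if for each $X$ and each standard solution $\ov c\colon1\to X\ot\ov X$, $c\colon1\to\ov X\ot X$ of the conjugate equations, there are antiunitaries $F(X)_{ij}\to F(\ov X)_{ji}$, $a\mapsto\ov a$, with
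\begin{equation}\label{eqn:Tracial}
m^*F(\ov c)1_i=\sum_{j,a}\Big(\frac{\mu_j}{\mu_i}\Big)^{1/2}a\ot\ov a,\qquad
m^*F(c)1_j=\sum_{i,a}\Big(\frac{\mu_i}{\mu_j}\Big)^{1/2}\ov a\ot a .
\end{equation}
Here $a$ runs over an orthonormal basis of $F(X)_{ij}$. The second formula follows from the first by the conjugate equations.

\begin{lem}\label{lem:Face}
A tracial weighted module has a regular connection.
\end{lem}
\begin{proof}
Let $\cA$ be spanned by symbols $u_X(b,a)$ for $a\in F(X)_{ik}$ and $b\in F(X)_{lj}$, linear in $a$ and antilinear in $b$, modulo the relations $u_Y(b,F(f)a)=u_X(F(f)^*b,a)$ for $f\colon X\to Y$. By semisimplicity, $\cA=\bigoplus_{Z\in\Irr(\sC)}\ov{F(Z)}\ot_{\C}F(Z)$. Set $p_{ij}=u_1(1_j,1_i)$, and define
\begin{align*}
u_X(b,a)\,u_Y(b',a')&=u_{X\ot Y}\big(m(b\ot b'),m(a\ot a')\big),\\
u_X(b,a)^*&=\Big(\frac{\mu_k\mu_l}{\mu_i\mu_j}\Big)^{1/2}u_{\ov X}(\ov b,\ov a).
\end{align*}
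The product is zero if the edges cannot be concatenated. Standard solutions are unique up to unitaries and are closed under sums and tensor products. The scalar in the involution is multiplicative along paths and is inverted on reversing them. So $\cA$ is a $*$-algebra, just as in Tannaka--Krein reconstruction \cite[Section 2.3]{NT13}.

The defining relations for $f=c$ and $f=\ov c$, together with \eqref{eqn:Tracial}, give
$$
\sum_{l,b}u_X(b,a)^*u_X(b,a')=\langle a',a\rangle p_{kj},\qquad
\sum_{k,a}u_X(b,a)u_X(b',a)^*=\langle b',b\rangle p_{il}.
$$
Thus the $u_X(b,a)$ are the coefficients of natural unitaries satisfying \eqref{eqn:Mult}. Define $\Tr(p_{ij})=\mu_i\mu_j$, and let $\Tr$ vanish on the summands with $Z\neq1$. Different summands are orthogonal for $\Tr$. For simple $Z$, the projections onto the unit object in $\ov Z\ot Z$ and $Z\ot\ov Z$ are $cc^*/d(Z)$ and $\ov c\,\ov c^{\,*}/d(Z)$. So \eqref{eqn:Tracial} yields
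$$
\Tr\big(u_Z(b,a)^*u_Z(b',a')\big)=\frac{\mu_k\mu_l}{d(Z)}\langle a',a\rangle\langle b,b'\rangle=\Tr\big(u_Z(b',a')u_Z(b,a)^*\big).
$$
Hence $\Tr$ is a faithful positive trace. Left multiplication is bounded by the unitarity relations, and finite sums of the $p_{ij}$ are local units. So $\cA$ is a Hilbert algebra. Its von Neumann algebra $\cN(F)$ carries the desired connection.
\end{proof}

We call $\cN(F)$ the \underline{face algebra}. It is \underline{Connes embeddable} if its corners by finite sums of the $p_{ij}$ are. In Example \ref{ex:Kac}, $\cN(F)=L^\infty(G)$.

\begin{proof}[Proof of Theorem \ref{thm:Examples}(3)]
Let $\sC\to\sD$ be the given functor. The regular module of $\sD$ is amenable by Example \ref{ex:Regular}. It is also tracial. Indeed, let $w$ run over orthonormal bases of the spaces $\sD(j\to\ov X\ot i)$, and put $w^\flat=(1_X\ot w^*)(\ov c\ot1_i)$. Then $m^*F(\ov c)1_i=\sum_{j,w}w^\flat\ot w$, and $w\mapsto w^\flat$ is $(d(j)/d(i))^{1/2}$ times an antiunitary, since Frobenius reciprocity preserves the trace inner product.

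A dimension preserving unitary tensor functor preserves standard solutions. So restricting this module to $\sC$ gives an amenable tracial weighted module $F$. By the face algebra of the functor we mean $\cN(F)$. If it is Connes embeddable, Lemma \ref{lem:Face} shows that $\sC$ is hyperlinear.
\end{proof}

\subsection{Categories with no amenable module}\label{sec:Limits}

Suppose $(F,\mu)$ is an amenable weighted module. By \eqref{eqn:Weight} and the Schur test, $\|n^X\|\le d(X)$ on $\ell^2(I)$. Testing on the vectors $\mu1_J$ gives $\|n^X\|\ge d(X)-\partial_XJ$. Hence $d(X)$ is the norm of a bipartite graph. No such graph has squared norm strictly between $4$ and $\|E_{10}\|^2=4.026\ldots$ \cite{GHJ89,Pop23}. So the Temperley--Lieb--Jones categories with index in this interval are not hyperlinear, and our results do not decide whether they are realized over $R$.

\end{document}
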